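\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\renewcommand{\epsilon}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\D}{\mathcal{D}}

\begin{document}

\title[Isometric Lagrangian immersions]{$C^{1,\frac12-\epsilon}$ Isometric Lagrangian immersions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an $h$-principle for isometric Lagrangian immersions of closed $n$-manifolds into $\C^n$, in every dimension $n\geq2$. For $\alpha<1/2$ a metric of class $C^{2\alpha}$ is induced by immersions of class $C^{1,\alpha}$, and this exponent is optimal. The same construction shows that every such metric is locally the Hessian of a $C^{2,\alpha}$ function in $C^{1,\alpha}$ coordinates. For smooth metrics of generic curvature in dimension $n\geq4$ both conclusions fail, even locally, when $\alpha>2/3$.
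\end{abstract}

\maketitle

\section{Introduction}

In 1954 J. F. Nash \cite{N} discovered that curvature places no restriction on isometric immersions of class $C^1$, and a year later N. Kuiper \cite{Ku} showed that one extra dimension suffices for the construction. How much H\"older regularity this flexibility can bear is known as the Borisov--Gromov problem. The exponent $1/2$ is expected to play a special role in it (cf. \cite{G2,CI}).

The exponents that have been reached in low codimension deteriorate with the dimension $n$. In codimension one Conti, De Lellis and Sz\'ekelyhidi \cite{CDS} obtained $1/(1+n+n^2)$, Cao, Hirsch and Inauen \cite{CHI} obtained $1/(1+n^2-n)$, and Inauen \cite{In} has recently reached $1/(2n-1)$. For immersions into $\R^{2n}$ with $n\geq3$ the exponent is $1/(n+1)$, due to Zhao. We refer to \cite{IL} for these results and an account of the field. If the codimension is allowed to be large much more is true.

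\begin{theorem}[K\"all\'en \cite{Ka}]\label{kallen}
Let $g$ be a metric of class $C^{2\alpha}$, $0<\alpha<1$, on a closed manifold. For every $\alpha'<\alpha$ it is induced by a $C^{1,\alpha'}$ embedding into a Euclidean space of sufficiently high dimension. In general this fails for $\alpha'>\alpha$.
\end{theorem}

Here we study a much more constrained problem. An immersion $f:M^n\to\C^n$ is \emph{Lagrangian} if multiplication by $i$ takes its tangent spaces to its normal spaces. By the theorem of Gromov and Lees \cite{G1,Le}, a closed manifold has a smooth Lagrangian immersion into $\C^n$ exactly when $TM\otimes\C$ is trivial. Prescribing the metric is another matter. A Lagrangian submanifold is locally the graph of a gradient, so it depends on a single function, just as a hypersurface does. Moore and Morvan \cite{MM} solved the local problem for surfaces by Cartan--K\"ahler theory and found three-dimensional metrics with no smooth local solution. There are global obstructions too. On a simply connected closed manifold the Lagrangian angle has a critical point, where the mean curvature vanishes and the scalar curvature cannot be positive. This rules out the round spheres.

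Our main result determines the optimal regularity of isometric Lagrangian immersions for metrics in every H\"older class below Lipschitz. We write $e$ for the Euclidean metric and call $h$ \emph{strictly short} if $g-h^*e$ is positive definite.

\begin{theorem}\label{main}
Let $0<\alpha<1/2$ and let $g$ be a $C^{2\alpha}$ metric on a closed manifold $M$ of dimension $n\geq2$. Let $h:M\to\C^n$ be a smooth strictly short Lagrangian immersion. For every $\epsilon>0$ there is a Lagrangian immersion $f\in C^{1,\alpha}(M,\C^n)$ with
\[f^*e=g\quad\text{and}\quad\|f-h\|_0\leq\epsilon.\]
\end{theorem}

Any Lagrangian immersion becomes strictly short after scaling. Hence $(M,g)$ has an isometric Lagrangian immersion of class $C^{1,\alpha}$ if and only if $TM\otimes\C$ is trivial. For instance, all round spheres and all smooth closed orientable Riemannian three-manifolds have one for every $\alpha<1/2$.

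A change of sign in the equation leads to a question from information geometry \cite{AN}: is every Riemannian metric locally the Hessian of a function in suitable coordinates? Amari and Armstrong \cite{AA} proved that in the smooth category the answer is negative for generic metrics when $n\geq3$ (for surfaces see also \cite{Br}). With less regularity it becomes positive.

\begin{theorem}\label{hessian}
Let $0<\alpha<1/2$ and let $g$ be a $C^{2\alpha}$ metric in dimension $n\geq2$. Around every point there are coordinates $y$ of class $C^{1,\alpha}$ and a function $\psi(y)$ of class $C^{2,\alpha}$ such that
\[g=\sum_{j,l}\frac{\partial^2\psi}{\partial y_j\partial y_l}\,dy_j\,dy_l.\]
\end{theorem}

We call such a pair $(y,\psi)$ a \emph{$C^{1,\alpha}$ Hessian chart}. The next result gives the limits of both theorems.

\begin{theorem}\label{obstruction}
\leavevmode
\begin{itemize}
\item[(i)] For $n\geq2$ and $0<\alpha<1/2$ there is a $C^{2\alpha}$ metric on $\R^n$ for which no nonempty open set has an isometric Lagrangian immersion, or a Hessian chart, of class $C^{1,\alpha'}$ with $\alpha'>\alpha$.
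\item[(ii)] For $n\geq4$ there is an open dense set of algebraic curvature tensors with the following property. If the curvature of a smooth metric at $p$ belongs to it, then no neighbourhood of $p$ has an isometric Lagrangian immersion, or a Hessian chart, of class $C^{1,\alpha}$ with $\alpha>2/3$.
\end{itemize}
\end{theorem}

For immersions, part (i) is essentially K\"all\'en's. We include a short proof that covers Hessian charts as well. For \emph{smooth} metrics and $n\geq4$ our results place the critical exponent in $[1/2,2/3]$. We do not decide what happens in that interval.

The closest earlier work that we know concerns isometric immersions into contact manifolds under a differential constraint. The $C^1$ theory goes back to Gromov \cite{G1} and D'Ambra \cite{DA}. Ried obtained a H\"older version based on the scheme of \cite{CDS} (see the account in \cite[Section 1.3]{IL}). We claim no novelty at the $C^1$ level.

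\section{Main ingredients and sketch of proof}

\subsection{The equation for graphs}

The Lagrangian graph $X\mapsto X+i\nabla\Phi(X)$ has induced metric $\Id+(D^2\Phi)^2$. Locally we therefore seek a function $\Phi$ and a change of variables $x=x(X)$ for which the \emph{deficit}
\begin{equation}\label{deficit}
\D=\kappa(x^*g-\Id)-(D^2\Phi)^2,\qquad x^*g=Dx^T(g\circ x)Dx,
\end{equation}
vanishes with $\kappa=1$. Hessian charts correspond to $\kappa=-1$. In these variables the Lagrangian condition holds exactly at all times.

\subsection{Heuristics of the method}

A wave of $\Phi$ in the direction $\xi$ moves the graph along the normal $i\xi$, so we are not free to choose the normal. Two waves interact unless their directions are orthogonal, and $n$ fixed orthogonal directions only produce diagonal metrics.

We use instead $n$ packets of waves of frequency $\lambda$, with directions at an angle of order $\tau$ from the coordinate axes. Their amplitudes have size $\delta^{1/2}$ and vary at frequency $\mu=\tau\lambda$. Such packets can produce a tensor with diagonal entries of size $\delta$ and off-diagonal entries of size $\tau\delta$. Their interactions are not negligible, but a change of variables moves the largest ones to the diagonal. What remains has size $\tau\delta$ on the diagonal and $\tau^2\delta$ off it.

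The error thus has the \emph{same shape} as the tensor we started with and is smaller by a factor $\tau$, while the frequency has grown by $\tau^{-1}$. Iterating gives $\delta\sim\lambda^{-1}$, which is the exponent $1/2$ whatever the dimension.

Several devices in the proof are borrowed. The leading part of the change of variables is Kuiper's strain \cite{Ku}. That a tangential strain can cancel the errors which are linear in the gradient of the amplitude was exploited by Mart\'inez \cite{Ma}. We remove these errors, and the interactions, by the integration by parts of \cite{CHI}. Mollification and the commutator estimate are used as in \cite{CDS}. The passage from charts to manifolds is a version of the adapted short immersions of Cao and Sz\'ekelyhidi \cite{CS}.

Section \ref{step} states the local result that we iterate over charts. Section \ref{lemmata} fixes the parameters, Section \ref{perturbation} constructs the packets and Section \ref{proofprop} proves the local result. Theorems \ref{main} and \ref{hessian} are deduced in Section \ref{initial}, and Theorem \ref{obstruction} is proved in Section \ref{rigidity}.

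\section{The inductive step}\label{step}

Fix $n\geq2$ and $0<\alpha<1/2$ until Section \ref{rigidity}. The norm $|E|$ of a matrix is the largest modulus of its entries.

A \emph{gauge} on a closed ball or a closed manifold is a continuous function $\rho\geq0$, smooth on $\{\rho>0\}$, such that there
\[|\nabla^m\rho|\leq C_m r^{2\alpha-m}\quad(m\geq1),\qquad\text{where }r=\rho^{1/(2\alpha)}.\]
Then $r$ is Lipschitz and $\rho\in C^{2\alpha}$. Positive constants are gauges. So is $(Ld)^{2\alpha}$, where $L>0$ and $d$ is the regularized distance to a compact set \cite[Chapter VI]{St}. A map $u$ is \emph{$\rho$-regular} if it is of class $C^{1,\alpha}$, is smooth on $\{\rho>0\}$, and satisfies there
\[|\nabla^mu|\leq C_mr^{1+\alpha-m}\quad(m\geq2).\]

The next proposition removes the deficit on the zero set of a second gauge $\sigma$, and keeps it zero where it already vanishes.

\begin{proposition}\label{induction}
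For every $\theta>0$ there is $\eta=\eta(\theta,n,\alpha)>0$ with the following property. Let $\kappa=\pm1$ and let $g$ be a $C^{2\alpha}$ metric on $\R^n$. Let $\rho,\sigma$ be gauges on a closed ball $B$, with $\sigma\geq1$ near $\partial B$. Let $x:B\to\R^n$ and $\Phi:B\to\R$ be such that $x$ and $\nabla\Phi$ are $\rho$-regular. Suppose that the deficit \eqref{deficit} belongs to $C^{2\alpha}$ and that
\[|g-\Id|,\ |Dx-\Id|,\ |D^2\Phi|,\ \rho\ \leq\eta,\qquad|\D-\rho\Id|\leq\eta\rho.\]
Then there are a gauge $\rho'$ and a pair $(x',\Phi')$ such that:
\begin{itemize}
\item[(i)] $\rho'\leq\rho$, and $\rho'=0$ on $\{\sigma=0\}$;
\item[(ii)] $(\rho',x',\Phi')=(\rho,x,\Phi)$ on $\{\sigma\geq1\}$;
\item[(iii)] $x'$ and $\nabla\Phi'$ are $\rho'$-regular, and $\|x'-x\|_1+\|\nabla\Phi'-\nabla\Phi\|_1\leq\theta$;
\item[(iv)] the deficit $\D'$ of $(x',\Phi')$ belongs to $C^{2\alpha}$ and $|\D'-\rho'\Id|\leq\theta\rho'$.
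\end{itemize}
\end{proposition}

It is essential that $\eta$ does not depend on the ball, on the H\"older norms, or on the constants $C_m$ of the data. These will be absorbed by a large initial frequency.

\section{Technical lemmata}\label{lemmata}

Fix $\beta>0$ with $2\alpha(1+\beta)<1$ and an integer $N\geq\max\{2,4/\beta\}$. Given a small $\tau>0$ and a large $\Lambda$, set
\[K=\tau^{-1-\beta},\qquad\delta_q=K^{-2\alpha q},\qquad\mu_q=\Lambda K^q,\qquad\lambda_q=\mu_q/\tau,\]
and put $\omega=\delta_{q+1}/\delta_q$ and $\gamma=(\tau/\omega)^{1/2}$. Then
\begin{equation}\label{relations}
\lambda_{q-1}=\tau^\beta\mu_q,\qquad\mu_q^{-2\alpha}=\Lambda^{-2\alpha}\delta_q,\qquad\tau\delta_q=\gamma^2\delta_{q+1}.
\end{equation}
Both $\omega$ and $\gamma$ tend to zero with $\tau$. We may assume that $\tau\leq\omega\leq1/8$ and $K^{1-\alpha}\geq2$.

The parameters are chosen in the following order. First comes $\tau$, depending on $\theta,n,\alpha$. Then we fix $q_0$ with $\delta_{q_0}\leq\tau^{10}$ and put $\eta=\delta_{q_0}$. Finally $\Lambda$ is chosen, depending on all the data.

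Until the end of Section \ref{proofprop}, $C$ denotes a constant depending only on $n$ and $\alpha$. A constant $C_*$ may also depend on $\tau$, the data and the order of a derivative, but not on $q$ or $\Lambda$. We write
\[F=O_\nu(a)\qquad\text{if}\qquad|\nabla^mF|\leq C_m\,a\,\nu^m\quad\text{for all }m\geq0.\]
Here $C_m$ must be independent of $q$, and for each fixed $m$ it must depend only on $n,\alpha,m$ once $\Lambda$ is large enough. Only finitely many of these constants enter the choice of $\tau$, so one $\Lambda$ serves for all that do. A plain $O(a)$ is a pointwise bound by $Ca$.

The shape of the errors is measured by the norm
\[|E|_\tau=\max\Big\{\max_j|E_{jj}|,\ \tau^{-1}\max_{j\neq l}|E_{jl}|\Big\},\qquad|E|\leq|E|_\tau\leq\tau^{-1}|E|.\]
We denote by $S_q$ the mollification of order $N$ at scale $1/\mu_q$ described in Section \ref{appendix}.

We now cut $\rho$ into layers of height about $\delta_q$. Fix a smooth $\zeta\geq0$ that vanishes on $(-\infty,1]$, satisfies $s-2\leq\zeta(s)^2\leq s-1$ for $s\geq1$, and equals $\sqrt{s-2}$ for $s\geq3$. Put
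\begin{equation}\label{truncation}
\rho_q=\rho-\delta_q\zeta(\rho/\delta_q)^2,\qquad\text{so that}\quad\min\{\rho,\delta_q\}\leq\rho_q\leq\min\{\rho,2\delta_q\}.
\end{equation}
In particular $\rho_{q_0}=\rho$. Fix also a smooth $t:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and define
\[p_q=(\rho_q-\rho_{q+1})^{1/2},\qquad t_q=t(\sigma/\delta_q),\qquad\chi_q=1-t(2\rho/\delta_q),\]
\[\Sigma_q=\{\rho\geq\delta_{q+1},\ \sigma\leq2\delta_q\},\qquad\Omega_q=\{\rho>\delta_{q+1}/8\}.\]

\begin{lemma}[Cut-offs]\label{cutoffs}
For $\Lambda$ large and $q\geq q_0$ the following hold.
\begin{itemize}
\item[(i)] $t_q,\chi_q=O_{\mu_q}(1)$ and $p_q=O_{\mu_q}(\delta_q^{1/2})$. The product $t_qp_q$ is supported in $\Sigma_q$, and $p_q^2\geq\delta_q/4$ on the support of $\chi_q$.
\item[(ii)] If $|X-X'|\leq2/\mu_q$ and $\rho(X)\geq\delta_{q+1}$, then $\rho(X)/2\leq\rho(X')\leq2\rho(X)$. The same is true of $\sigma$.
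\item[(iii)] The $2/\mu_q$-neighbourhood of $\Sigma_q$ lies in the interior of $B$ and in $\Omega_q\cap\{\sigma\leq\delta_{q-1}\}$.
\end{itemize}
\end{lemma}

\textsc{Proof:} where $\rho\leq\delta_q$ we have $p_q=\delta_{q+1}^{1/2}\zeta(\rho/\delta_{q+1})$. Where $\rho\geq\delta_q/2$ we have $p_q^2\geq\delta_q/2-2\delta_{q+1}\geq\delta_q/4$. Hence $\delta_q^{-1/2}p_q$, $\chi_q$ and $t_q$ are smooth functions of $\rho/\delta_q$ or $\sigma/\delta_q$. These functions do not depend on $q$ and are constant near $0$ and near $\infty$. By the definition of a gauge, the $m$-th derivatives in $X$ are bounded by $C_*K^{qm}=C_*\Lambda^{-m}\mu_q^m$. This gives (i).

For (ii), note that $|r(X)-r(X')|\leq C_*\Lambda^{-1}K^{-q}$ while $r(X)\geq K^{-q-1}$. Part (iii) follows, because $\{\sigma\leq2\delta_{q_0}\}$ is a compact subset of the interior of $B$. \qed

\begin{lemma}[Changes of variables]\label{change}
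Let $y$ be a $\rho$-regular bi-Lipschitz diffeomorphism defined on a closed ball. Then $\tilde\rho=\rho\circ y^{-1}$ satisfies the estimates of a gauge, and $u\circ y^{-1}$ is $\tilde\rho$-regular whenever $u$ is $\rho$-regular. If a tensor $F$ is of class $C^{2\alpha}$ and $|F|\lesssim\rho$, then $(y^{-1})^*F$ is of class $C^{2\alpha}$.
\end{lemma}

\textsc{Proof:} the first two claims follow from the chain rule, since $r$ is bounded. For the third it is enough to see that $bF\in C^{2\alpha}$ whenever $b$ is bounded and $|\nabla b|\lesssim1/r$, as holds for the entries of $(Dy)^{-1}$.

Let $c>0$ be small. If $|X-X'|\geq c\,r(X)$, then $|bF|\lesssim|X-X'|^{2\alpha}$ at both points. Otherwise $r$ is comparable to $r(X)$ on the segment joining them, and
\[|F(X)|\,|b(X)-b(X')|\lesssim r(X)^{2\alpha-1}|X-X'|\lesssim|X-X'|^{2\alpha}.\]
This proves the claim. \qed

\section{The perturbation}\label{perturbation}

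The next lemma is the core of the paper. For a totally symmetric $3$-tensor $Q$ we write $Q(\nabla\varphi)_{jl}=\sum_mQ_{jlm}\partial_m\varphi$. We denote by $\#(j,l,m)$ the number of distinct indices among $j,l,m$.

\begin{lemma}[Packets]\label{packets}
Let $\mu=\tau\lambda$ and $T=a^2(\Id+Y)$, where $a=O_\mu(\delta^{1/2})$ has compact support and $Y$ is symmetric. Suppose that near the support of $a$
\[|Y|_\tau\leq\frac1{4n^2},\qquad Y_{jj}=O_\mu(1),\qquad Y_{jl}=O_\mu(\tau)\quad(j\neq l),\]
and let $Q$ be a totally symmetric tensor with
\[Q_{jlm}=O_\mu\big(\delta^{1/2}\lambda\,\tau^{\#(j,l,m)-1}\big).\]
Then there are a function $\varphi=O_\lambda(\delta^{1/2}\lambda^{-2})$ and a vector field $w=O_\lambda(\delta\lambda^{-1})$, both supported in the support of $a$, such that
\begin{gather}
|\partial_j\partial_l\partial_m\varphi|\leq C\delta^{1/2}\lambda\,\tau^{\#(j,l,m)-1},\label{third}\\
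\big|(D^2\varphi)^2-2Q(\nabla\varphi)-2\sym Dw-T\big|_\tau\leq C\tau\delta.\label{error}
\end{gather}
\end{lemma}

\textsc{Proof:} we use functions of $X$ and of $2\pi$-periodic variables $s_1,\ldots,s_n$, which are evaluated in the end at $s_j=\lambda X_j$. On such functions $\partial_l$ denotes the derivative in $X_l$ with the $s_j$ frozen. It costs a factor $\mu$ in the estimates. We write $\langle\cdot\rangle_j$ for the mean in $s_j$. For a function of mean zero in $s_j$, we write $I_j$ for its primitive in $s_j$ of mean zero.

\textsc{The amplitudes:} for $l\neq j$ let $k_l^+=2l-1$ and $k_l^-=2l$, and put
\[a_{jl}^\pm=a\left(\frac{k_l^\pm}{k_l^++k_l^-}\right)^{1/2}\left(\frac{1+Y_{jj}}{n-1}\pm\frac{k_l^\mp\,Y_{jl}}{2\tau}\right)^{1/2}.\]
The last bracket is at least $1/(2n)$, so $a_{jl}^\pm=O_\mu(\delta^{1/2})$. These amplitudes satisfy
\begin{equation}\label{amplitudes}
(a_{jl}^+)^2+(a_{jl}^-)^2=\frac{T_{jj}}{n-1},\qquad\frac{(a_{jl}^+)^2}{k_l^+}-\frac{(a_{jl}^-)^2}{k_l^-}=\frac{T_{jl}}{2\tau}.
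\end{equation}
Define
\[F_j(X,s_j)=\sqrt2\sum_{l\neq j}\sum_\pm\frac{a_{jl}^\pm(X)}{(k_l^\pm)^2}\cos(k_l^\pm s_j\pm\mu X_l),\qquad\varphi=\frac1{\lambda^2}\sum_jF_j(X,\lambda X_j).\]
The bound on $\varphi$ is clear. In the $j$-th summand every derivative in a direction other than $X_j$ costs only $\tau\lambda$, which gives \eqref{third}.

Let a prime denote the derivative of $F_j$ in $s_j$. Distinct harmonics are orthogonal. A derivative falling on an amplitude leaves the product of a sine and a cosine, which has mean zero. Therefore \eqref{amplitudes} yields
\begin{equation}\label{means}
\big\langle(F_j'')^2\big\rangle_j=T_{jj},\qquad\lambda^{-1}\big\langle F_j''\,\partial_lF_j'\big\rangle_j=\tfrac12T_{jl}\quad(l\neq j).
\end{equation}

\textsc{The error terms:} the actual derivatives of $\varphi$ are, for $j\neq l$,
\begin{align*}
(\nabla\varphi)_j&=\lambda^{-1}F_j'+O(\tau\delta^{1/2}\lambda^{-1}),\\
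(D^2\varphi)_{jj}&=F_j''+O(\tau\delta^{1/2}),\\
(D^2\varphi)_{jl}&=\lambda^{-1}(\partial_lF_j'+\partial_jF_l')+O(\tau^2\delta^{1/2}).
\end{align*}
In particular $(D^2\varphi)_{jl}=O(\tau\delta^{1/2})$. Put $V=(D^2\varphi)^2-2Q(\nabla\varphi)-T$. Using the hypothesis on $Q$ we find
\begin{equation}\label{V}
V_{jj}=P_j+O(\tau\delta),\qquad V_{jl}=P_{jl}+P_{lj}+O(\tau^2\delta),
\end{equation}
where
\begin{align*}
P_j(X,s_j)&=(F_j'')^2-T_{jj}-2\lambda^{-1}Q_{jjj}F_j',\\
P_{jl}(X,s_j,s_l)&=\lambda^{-1}F_j''(\partial_lF_j'+\partial_jF_l')-\tfrac12T_{jl}-2\lambda^{-1}Q_{jjl}F_j'.
\end{align*}
These are trigonometric polynomials of bounded degree, with coefficients $O_\mu(\delta)$ and $O_\mu(\tau\delta)$ respectively. Both have mean zero in $s_j$. This follows from \eqref{means}, since $F_j'$ and $F_j''$ have mean zero and $F_l$ does not depend on $s_j$.

\textsc{The strain:} we may therefore define
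\[w_l=\frac1{2\lambda}I_lP_l+\frac1\lambda\sum_{j\neq l}I_j\Big(P_{jl}-\frac1{2\lambda}\partial_lI_jP_j\Big).\]
Then $w=O_\lambda(\delta\lambda^{-1})$, and the sum over $j$ is $O_\lambda(\tau\delta\lambda^{-1})$. Hence
\[2(Dw)_{ll}=P_l+O(\tau\delta).\]
For $j\neq l$, the only term of $w_l$ that depends on $s_j$ is the $j$-th term of the sum. So
\[(Dw)_{lj}=\frac1{2\lambda}\partial_jI_lP_l+P_{jl}-\frac1{2\lambda}\partial_lI_jP_j+O(\tau^2\delta).\]
The first and third terms together are antisymmetric in $j$ and $l$. Thus $2(\sym Dw)_{jl}=P_{jl}+P_{lj}+O(\tau^2\delta)$. Comparing with \eqref{V} proves \eqref{error}. \qed

\section{Proof of Proposition \ref{induction}}\label{proofprop}

Starting from $(x_{q_0},\Phi_{q_0})=(x,\Phi)$ we construct
\[x_{q+1}=x_q+v_q,\qquad\Phi_{q+1}=\Phi_q+\varphi_q.\]
Write $A_q=D^2\Phi_q$ and $g_q=S_qg$. Let $\D_q$ be the deficit of $(x_q,\Phi_q)$, and let $\widehat\D_q$ be the same expression with $g_q$ in place of $g$. The intended size of the deficit, and the error, are
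\[b_q=\rho-\sum_{q_0\leq s<q}t_s^2p_s^2,\qquad E_q=\D_q-b_q\Id.\]
On $\{\sigma\leq\delta_{q-1}\}$ all the $t_s$ in this sum equal one, so $b_q=\rho_q$ there.

At step $q$ we assume the following.
\begin{itemize}
\item[(a)] For $q_0\leq s<q$, the maps $\varphi_s=O_{\lambda_s}(\delta_s^{1/2}\lambda_s^{-2})$ and $v_s=O_{\lambda_s}(\delta_s^{1/2}\lambda_s^{-1})$ are supported in $\Sigma_s$, and $\varphi_s$ satisfies \eqref{third} with $\delta_s$ and $\lambda_s$.
\item[(b)] For $q_0\leq s<q$ we have $\widehat\D_{s+1}-\widehat\D_s=O_{\lambda_s}(\delta_s)$ on $\Omega_s$.
\item[(c)] $|E_q|_\tau\leq\gamma\rho_q$ on $\{\sigma\leq\delta_{q-1}\}$.
\end{itemize}
For $q=q_0$ the first two are void, and the third holds because $\eta/\tau\leq\gamma$.

The constants will not grow along the induction. Those for $\varphi_q$ come from (c) alone, those for $v_q$ from the ones for the $\varphi_s$, and those in (b) from the ones in (a).

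\textsc{Bounds for the current pair:} summing (a) gives
\begin{equation}\label{small}
|A_q|+|Dx_q-\Id|\leq\eta+C\delta_{q_0}^{1/2}\leq C\tau^5.
\end{equation}
On $\Omega_q$ the derivatives of order $m\geq1$ of $D^2\Phi$ and $Dx$ are at most $C_*\delta_q^{1/2}K^{qm}$, by $\rho$-regularity. The factor $C_*$ is absorbed by $\Lambda^m$. Adding the geometric sums that come from (a), we obtain on $\Omega_q$
\begin{gather}
\nabla A_q,\ \nabla Dx_q=O_{\lambda_{q-1}}\big(\delta_{q-1}^{1/2}\lambda_{q-1}\big),\label{old}\\
|\partial_j\partial_l\partial_m\Phi_q|\leq C\delta_q^{1/2}\lambda_q\,\tau^{\#(j,l,m)-1}.\label{oldthird}
\end{gather}
For the metric, \eqref{relations} and Lemma \ref{mollifiers} give
\begin{equation}\label{metric}
|g-g_q|\leq C_*\Lambda^{-2\alpha}\delta_q,\qquad|\nabla^mg_q|\leq C_*\Lambda^{-2\alpha}\delta_q\mu_q^m\quad(m\geq1).
\end{equation}
In particular, for $\Lambda$ large,
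\begin{equation}\label{hat}
|\D_q-\widehat\D_q|\leq\tau^3\delta_q.
\end{equation}

We first check that mollification loses very little of the error.

\begin{lemma}\label{smooth}
Suppose $\rho(X)\geq\delta_q/2$, and let $U$ be the set of points of $B$ within distance $1/\mu_q$ of $X$. The oscillation of $E_q$ on $U$ is at most $C_*\delta_q$. If in addition $X\in\Sigma_q$, then $|E_q-S_qE_q|(X)\leq C\tau^3\delta_q$.
\end{lemma}

\textsc{Proof:} let $s_0$ be the least $s\geq q_0$ with $\delta_{s+1}\leq2\rho(X)$. Then $s_0\leq q$. By Lemma \ref{cutoffs} (ii), the set $U$ misses $\Sigma_s$ for $s<s_0$ and lies in $\Omega_s$ for $s\geq s_0$. Hence on $U$
\[E_q=E_{q_0}+(\widehat\D_{s_0}-\D_{s_0})+(\D_q-\widehat\D_q)+\sum_{s_0\leq s<q}H_s,\]
where $H_s=\widehat\D_{s+1}-\widehat\D_s+t_s^2p_s^2\Id$ is $O_{\lambda_s}(\delta_s)$ by (b).

The first term is a fixed $C^{2\alpha}$ function, so its oscillation on $U$ is at most $C_*\mu_q^{-2\alpha}$. The second term equals $\kappa\,x^*(g_{s_0}-g)$. Since $|\nabla Dx|\leq C\mu_{s_0}$ on $U$, its oscillation is at most
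\[C_*\mu_q^{-2\alpha}+C_*\mu_{s_0}^{-2\alpha}\,\mu_{s_0}/\mu_q\leq C_*\mu_q^{-2\alpha}.\]
By \eqref{relations} and \eqref{hat}, the first three terms together have oscillation at most $C\tau^3\delta_q$.

The last sum has oscillation at most $C\sum_{s<q}\delta_s\lambda_s/\mu_q\leq C_*\delta_q$, because $2\alpha<1$. Finally, if $X\in\Sigma_q$, Lemma \ref{mollifiers} gives
\[\sum_s|H_s-S_qH_s|(X)\leq C\sum_{s<q}\delta_s(\lambda_s/\mu_q)^N\leq C\delta_{q-1}\tau^{\beta N}\leq C\tau^3\delta_q.\]
Both claims follow. \qed

\textsc{The new pair:} we drop the index $q$ from $\delta_q,\mu_q,\lambda_q$. Near $\Sigma_q$ define
\[a=t_qp_q,\qquad Y=\chi_q\,p_q^{-2}S_qE_q,\qquad\tilde A=S_qA_q,\qquad Q=\nabla\tilde A=S_qD^3\Phi_q,\]
with $Y=0$ where $\chi_q=0$. By Lemma \ref{cutoffs} (iii), these mollifications only involve points at which (c), \eqref{old} and \eqref{oldthird} hold. In particular $|Y|_\tau\leq C\gamma$, and all the hypotheses of Lemma \ref{packets} are met when $\tau$ is small. The lemma provides $\varphi_q=\varphi$ and $w$ for the tensor
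\[T_q=t_q^2\big(p_q^2\Id+\chi_qS_qE_q\big).\]
The matrix $G=Dx_q^T(g_q\circ x_q)$ is close to the identity by \eqref{small}. Set
\[W=\tilde A\nabla\varphi+w,\qquad v_q=\kappa\,S_q(G^{-1})\,W.\]
Since $\tilde A=O_\mu(\tau^5)$ and $\delta^{1/2}\leq\tau^5$, we have
\begin{equation}\label{v}
W,\ v_q=O_\lambda(\tau^5\delta^{1/2}\lambda^{-1}).
\end{equation}
This proves (a) for $s=q$.

\textsc{The new deficit:} recall that $\delta_{q-1}\leq\delta/\tau$. By \eqref{old} and \eqref{metric} we have $\nabla G=O_\mu(\tau^{-1}\delta^{1/2}\mu)$ on $\Omega_q$. Therefore, on $\Sigma_q$,
\[G\,S_q(G^{-1})-\Id=O_\mu(\tau^{-1}\delta^{1/2}),\qquad\nabla S_q(G^{-1})=O_\mu(\tau^{-1}\delta^{1/2}\mu).\]
Together with \eqref{v} this gives $G\,Dv_q=\kappa DW+O_\lambda(\tau^4\delta)$. Now
\begin{align*}
x_{q+1}^*g_{q+1}-x_q^*g_q={}&2\sym(G\,Dv_q)+Dv_q^T(g_q\circ x_q)Dv_q\\
&+Dx_{q+1}^T\big(g_{q+1}\circ x_{q+1}-g_q\circ x_q\big)Dx_{q+1}.
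\end{align*}
The second term is $O_\lambda(\tau^{10}\delta)$. For the third we use \eqref{metric}, the bound $|v_q|\leq1/\mu$, and the fact that $Dx_q,Dx_{q+1}=O_\lambda(1)$ on $\Omega_q$. They show that its derivatives of order $m\geq0$ are at most $C_*\Lambda^{-2\alpha}\delta\lambda^m$ there. Consequently, on $\Omega_q$,
\begin{equation}\label{tangential}
\kappa\big(x_{q+1}^*g_{q+1}-x_q^*g_q\big)=2\sym DW+O_\lambda(\tau^3\delta).
\end{equation}
Next, \eqref{old}, Lemma \ref{mollifiers} and $\beta N\geq4$ give $A_q-\tilde A=O_\mu(\tau^3\delta^{1/2})$ on $\Sigma_q$. Hence
\begin{equation}\label{normal}
A_{q+1}^2-A_q^2=\tilde A\,D^2\varphi+D^2\varphi\,\tilde A+(D^2\varphi)^2+O_\lambda(\tau^3\delta).
\end{equation}
Because $Q$ is totally symmetric,
\[2\sym DW=\tilde A\,D^2\varphi+D^2\varphi\,\tilde A+2Q(\nabla\varphi)+2\sym Dw.\]
Subtracting \eqref{normal} from \eqref{tangential} we arrive at
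\[\widehat\D_{q+1}-\widehat\D_q=-(D^2\varphi)^2+2Q(\nabla\varphi)+2\sym Dw+O_\lambda(\tau^3\delta)\quad\text{on }\Omega_q.\]
This proves (b) for $s=q$. Combining it with \eqref{error}, and with \eqref{hat} for $q$ and $q+1$, we get
\begin{equation}\label{recursion}
E_{q+1}=E_q-t_q^2\chi_qS_qE_q+R_q,\qquad|R_q|_\tau\leq C\tau\delta_q=C\gamma^2\delta_{q+1}.
\end{equation}
The remainder $R_q=\D_{q+1}-\D_q+T_q$ vanishes outside $\Sigma_q$.

\textsc{Closing the induction:} on $\{\sigma\leq2\delta_q\}$ write \eqref{recursion} as
\[E_{q+1}=(1-t_q^2)E_q+t_q^2(1-\chi_q)E_q+t_q^2\chi_q(E_q-S_qE_q)+R_q.\]
Where $\chi_q<1$ we have $\rho<\delta_q$, so no earlier step has acted and $E_q=E_{q_0}$. There $\rho_{q+1}\geq\tau\rho$ by \eqref{truncation}, and so $|E_q|_\tau\leq\tau^9\rho\leq\tau^8\rho_{q+1}$.

The last two terms vanish outside $\Sigma_q$, and on $\Sigma_q$ we have $\rho_{q+1}\geq\delta_{q+1}$. By Lemma \ref{smooth} and \eqref{recursion} their $|\cdot|_\tau$ norms are at most $C\gamma^2\rho_{q+1}$. For $\tau$ small we conclude that
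\begin{equation}\label{closing}
|E_{q+1}|_\tau\leq\gamma(1-t_q^2)\rho_q+\gamma\rho_{q+1}\quad\text{on }\{\sigma\leq2\delta_q\}.
\end{equation}
Since $t_q=1$ on $\{\sigma\leq\delta_q\}$, this contains (c) for $q+1$.

\textsc{End of proof:} by (a) and Lemma \ref{series}, $x_q$ and $\nabla\Phi_q$ converge in $C^1$ to maps $x'$ and $\nabla\Phi'$ of class $C^{1,\alpha}$. Their $C^1$ distance from the initial maps is at most $C\tau^5\leq\theta$. Let $\rho'$ and $E'$ be the uniform limits of $b_q$ and $E_q$. Property (ii) is clear.

On $\{\sigma=0\}$ we have $b_q=\rho_q\to0$, so $\rho'=0$, and $E'=0$ by (c). On $\{\sigma>2\delta_{q_0}\}$ nothing has changed. At any other point let $q$ be such that $2\delta_{q+1}<\sigma\leq2\delta_q$. No later step acts there, so $E'=E_{q+1}$ and
\[\rho'=b_{q+1}=(1-t_q^2)\rho_q+t_q^2\rho_{q+1}.\]
By \eqref{closing} we therefore have $|E'|\leq2\gamma\rho'\leq\theta\rho'$ everywhere. By \eqref{truncation},
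\[\min\{\rho,\omega\sigma/2\}\leq\rho'\leq\min\{\rho,\sigma/\omega\},\]
which proves (i).

From here on the constants may depend on $\Lambda$. Let $r'=(\rho')^{1/(2\alpha)}$. Near a point where $\rho'>0$ only finitely many steps act. If the point lies in $\Sigma_s$, then $\rho'\lesssim\sigma\lesssim\delta_s$, that is, $K^s\lesssim1/r'$. Summing over these $s$,
\[\sum\delta_s\mu_s^m\lesssim(r')^{2\alpha-m}\quad(m\geq1),\qquad\sum\delta_s^{1/2}\lambda_s^{m-1}\lesssim(r')^{1+\alpha-m}\quad(m\geq2).\]
The initial data obey the same bounds because $r'\leq r$. Thus $\rho'$ is a gauge and (iii) holds.

It remains to see that $\D'=E'+\rho'\Id$ is of class $C^{2\alpha}$. Suppose $1/\mu_{q+1}<|X-X'|\leq1/\mu_q$ with $q\geq q_0$. If $\rho<\delta_q/2$ at both points, then $|E'|\lesssim\delta_q$ at both. Otherwise we use Lemma \ref{smooth} and the bound $|E'-E_q|\leq C\delta_q$, which follows from \eqref{recursion}. In either case
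\[|E'(X)-E'(X')|\lesssim\delta_q\lesssim|X-X'|^{2\alpha}.\]
This proves (iv) and the proposition. \qed

\section{The initial step and proofs of Theorems \ref{main} and \ref{hessian}}\label{initial}

The initial step is one stage of the Nash--Kuiper construction, carried out among Lagrangian immersions.

\begin{lemma}\label{first}
Let $h:M\to\C^n$ be a smooth Lagrangian immersion, strictly short for a smooth metric $\tilde g$. There are smooth Lagrangian immersions $f$ for which $\|f-h\|_0+\|f^*e-\tilde g\|_0$ is arbitrarily small.
\end{lemma}

\textsc{Proof:} by Nash's decomposition \cite{N}, $\tilde g-h^*e$ is a finite sum of terms $a^2du^2$. Here $a$ is smooth and compactly supported in a chart, and $u$ is a nonzero linear function of the coordinates. It suffices to add one such term with an arbitrarily small error. Gradients and norms refer to $h^*e$, and we put $\xi=\nabla u/|\nabla u|^2$.

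Let $L(s)$ be the mean over $t$ of $\sqrt{1+s^2\cos^2t}$. The map $s\mapsto\operatorname{sgn}(s)\sqrt{L(s)^2-1}$ is a smooth diffeomorphism of $\R$. So there is a smooth function $s$, with the same support as $a$, such that $L(s)^2=1+a^2|\nabla u|^2$.

Weinstein's neighbourhood theorem \cite{W} extends $h$ to a symplectic immersion $\Psi$ of a neighbourhood of the zero section of $T^*M$. Its derivative in the fibre directions along the zero section can be taken to be $p\mapsto i\,Dh(p^\sharp)$. For large $\lambda$ set
\[\varphi=-\lambda^{-2}s|\nabla u|^{-2}\cos(\lambda u),\qquad F=\Psi\circ d\varphi.\]
The map $F$ is Lagrangian and tends uniformly to $h$ as $\lambda\to\infty$. Moreover $DF=Dh+is\cos(\lambda u)\,Dh(\xi)\,du+o(1)$, so that
\[F^*e=h^*e+s^2\cos^2(\lambda u)|\nabla u|^{-2}du^2+o(1).\]

To remove the oscillation let
\[Z(x,t)=\int_0^t\Big(\frac{\sqrt{1+s(x)^2\cos^2t'}}{L(s(x))}-1\Big)dt',\qquad\Xi(x)=x+\lambda^{-1}Z(x,\lambda u)\,\xi.\]
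The function $Z$ is periodic in $t$. We have $D\Xi=\Id+\partial_tZ\,\xi\otimes du+o(1)$, and $1+\partial_tZ$ has a positive lower bound. Thus $\Xi$ is a local diffeomorphism equal to the identity outside a compact subset of the chart, and hence a diffeomorphism. Splitting the tangent space into $\ker du$ and $\R\xi$ one finds
\[\Xi^*(h^*e+a^2du^2)=F^*e+o(1).\]
As $D\Xi^{-1}$ stays bounded, $F\circ\Xi^{-1}$ has the required properties. \qed

\textsc{Proof of Theorem \ref{main}:} in this proof $C$ depends only on $n$. Choose a small $\eta_{n+1}>0$. For $k=n,\ldots,0$ choose $\theta_k$ much smaller than $\eta_{k+1}$, and then $\eta_k$ much smaller than both $\theta_k$ and $\eta(\theta_k,n,\alpha)$. We may assume that $h$ is strictly short for $(1-\eta_0)g$. Applying Lemma \ref{first} to a smooth approximation of this metric, we get a smooth Lagrangian immersion $f_0$ with
\[\|f_0-h\|_0\leq\epsilon/2,\qquad|g-f_0^*e-\eta_0g|_g\leq\eta_0^2.\]

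Call a Lagrangian immersion $f$ \emph{$k$-adapted} if there is a gauge $\rho\leq\eta_k$ on $M$ such that $f$ is $\rho$-regular, $g-f^*e\in C^{2\alpha}$, and
\[|g-f^*e-\rho g|_g\leq\eta_k\rho,\qquad|Df-Df_0|_g\leq\eta_k.\]
The map $f_0$ is $0$-adapted, with the constant gauge $\eta_0$.

Around any point there are a chart and a unitary motion of $\C^n$ in which $Df_0(0)$ is the inclusion $\R^n\subset\C^n$. On a small closed ball $B_R$ of this chart we have $|Df_0-Df_0(0)|+|g-\Id|\leq C\eta_0$. Extend $g$ from $B_R$ to $\R^n$ by composing its coefficients with the radial retraction.

Cover $M$ by finitely many compact sets $Z_{k,j}$, $0\leq k\leq n$, with open neighbourhoods $U_{k,j}$ that are pairwise disjoint for fixed $k$. We require each $U_{k,j}$ to lie in the ball $B_{R/4}$ of one of these charts. For instance, take a fine triangulation and let the $Z_{k,j}$ be the closed stars, in the second barycentric subdivision, of the barycentres of the $k$-simplices.

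Suppose $f_k$ is $k$-adapted with gauge $\rho$, and work in the chart containing $U_{k,j}$. The map $X=\operatorname{Re}f_k$ satisfies $|DX-\Id|\leq C\eta_k$. It is therefore bi-Lipschitz on $B_R$. Its image contains the closed ball $B$ of centre $X(0)$ and radius $R/2$, whose interior contains $X(B_{R/4})$. Let $x=X^{-1}$ on $B$. Since $f_k$ is Lagrangian, $(\operatorname{Im}f_k)\circ x=\nabla\Phi$ for some $\Phi$. The deficit \eqref{deficit} with $\kappa=1$ is then $x^*(g-f_k^*e)$.

Take a gauge $\sigma$ on $B$ that vanishes on $X(Z_{k,j})$ and is at least one outside a compact subset of $X(U_{k,j})$. By Lemma \ref{change}, the hypotheses of Proposition \ref{induction} hold for the gauge $\rho\circ x$, with $C\eta_k$ in place of $\eta$. We apply the proposition with $\theta=\theta_k$.

The resulting map $x'$ is bi-Lipschitz, because $Dx'$ is close to the identity on a ball. It agrees with $x$ outside a compact subset of $X(U_{k,j})$, so it maps $X(U_{k,j})$ onto $U_{k,j}$. On this set we define $f_{k+1}$ by
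\[f_{k+1}(x'(X))=X+i\nabla\Phi'(X),\]
and we replace the gauge by $\rho'\circ(x')^{-1}$. We do this for every $j$ and change nothing elsewhere.

The matrices $Dx'-\Id$, $D^2\Phi'$ and $(x')^*g-\Id$ are bounded by $C\theta_k$. Hence the proposition and Lemma \ref{change} show that $f_{k+1}$ is $(k+1)$-adapted and that $\|f_{k+1}-f_k\|_0\leq C\theta_k$. The new gauge vanishes on the sets $x'(X(Z_{k,j}))$ and wherever $\rho$ did. Indeed, each $v_q$ vanishes where $\rho\circ x=0$, so $x'=x$ there.

The sets $x'(X(Z_{k,j}))$ are slight displacements of the $Z_{k,j}$. By \eqref{v} we have $\|x'-x\|_0\leq C_*/\Lambda$, which is as small as we wish. We therefore take $\sigma$ to vanish on a compact neighbourhood of $X(Z_{k,j})$ in $X(U_{k,j})$, and then take $\Lambda$ large. With this choice the new gauge vanishes on $Z_{k,j}$ itself.

After $n+1$ rounds the gauge is identically zero. Thus $f=f_{n+1}$ is an isometric Lagrangian immersion of class $C^{1,\alpha}$, and $\|f-h\|_0\leq\epsilon$ if $\eta_{n+1}$ is small enough. \qed

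\textsc{Proof of Theorem \ref{hessian}:} fix a small $\theta$ and let $\eta=\eta(\theta,n,\alpha)$. Choose coordinates centred at the given point in which $g(0)=(1-\eta/2)\Id$. After dilating the coordinates and multiplying $g$ by a constant, we may assume that $|g-g(0)|\leq\eta^2/2$ on the unit ball $B$. Extend $g$ to $\R^n$ as above.

Apply Proposition \ref{induction} with $\kappa=-1$, $x=\mathrm{id}$, $\Phi=0$, $\rho=\eta/2$ and a gauge $\sigma$ that vanishes on $B_{1/2}$. Writing $A=D^2\Phi'$ we obtain
\[(x')^*g=\Id-A^2\quad\text{on }B_{1/2},\]
and $x'(B_{1/2})$ is a neighbourhood of the origin.

Put $y=X+\nabla\Phi'$ and $z=X-\nabla\Phi'$. Then $y$ is a $C^{1,\alpha}$ diffeomorphism. The derivative of $z$ with respect to $y$ is the symmetric matrix $(\Id-A)(\Id+A)^{-1}$. Hence $z=\nabla\psi(y)$ with $\psi\in C^{2,\alpha}$, and
\[Dy^T\,D^2\psi(y)\,Dy=Dy^TDz=\Id-A^2=(x')^*g.\]
So $y\circ(x')^{-1}$ and $\psi$ form the desired chart. \qed

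\section{The obstructions and proof of Theorem \ref{obstruction}}\label{rigidity}

The two problems can be treated together. Given a Hessian chart $(y,\psi)$ put $z=\nabla\psi(y)$ and
\[f=\tfrac12(y+z)+\tfrac i2(y-z),\qquad\text{where now }i^2=+1\text{ and }\bar i=-i.\]
Writing a star for the conjugate transpose, we have
\begin{equation}\label{hermitian}
(Df)^*Df=g.
\end{equation}
With $i^2=-1$ the same equation describes isometric Lagrangian immersions. In this section a subscript $\ell$ on $f$, $g$ or $u$ denotes a standard mollification at scale $\ell$, and all estimates are local.

\textsc{Proof of part} (i): let $g=e+u(x_1)\,dx_2^2$, where
\[u(t)=c\sum_{k\geq1}2^{-2\alpha k}\cos(2^kt)\]
and $c>0$ is small. This metric is of class $C^{2\alpha}$ by Lemma \ref{series}. Suppose that $f\in C^{1,\alpha'}$, with $\alpha'<1$, solves \eqref{hermitian} on an open set. Let $\langle\cdot,\cdot\rangle$ be the real part of the Hermitian product and put $G_{jl}=\langle\partial_jf_\ell,\partial_lf_\ell\rangle$. Then
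\[\partial_1^2G_{22}+\partial_2^2G_{11}-2\partial_1\partial_2G_{12}=2\langle\partial_1\partial_2f_\ell,\partial_1\partial_2f_\ell\rangle-2\langle\partial_1^2f_\ell,\partial_2^2f_\ell\rangle.\]
The right side is $O(\ell^{2\alpha'-2})$, and so is $\|G-g_\ell\|_2$ by Lemma \ref{commutator}. Therefore $|u_\ell''|\lesssim\ell^{2\alpha'-2}$ on an interval.

Take $\ell=c'2^{-k}$ with $c'$ small and fixed. Integrate $u_\ell''$ against $\cos(2^kt)$ times a fixed nonnegative bump function in that interval. The $k$-th term of the series contributes an amount comparable to $2^{(2-2\alpha)k}$, and the others contribute $O(1)$ in total. Letting $k\to\infty$ gives $\alpha'\leq\alpha$. \qed

For part (ii) we need some linear algebra. In an orthonormal frame $e_j$ with coframe $\vartheta^j$, we view a curvature tensor $R$ as a skew matrix of $2$-forms. We view a totally symmetric $3$-tensor $Q$ as the symmetric matrix of $1$-forms $Q_{ab}=\sum_kQ_{kab}\vartheta^k$.

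\begin{lemma}\label{algebra}
For $n\geq4$ the map $Q\mapsto R\wedge Q-Q\wedge R$ is injective for an open dense set of algebraic curvature tensors $R$.
\end{lemma}

\textsc{Proof:} injectivity is a Zariski open condition, so one example is enough. We take $R=R^0+sR^1$. Here $R^0_{ab}=K_{ab}\,\vartheta^a\wedge\vartheta^b$ with $K$ symmetric. The only nonzero components of $R^1$ have four distinct indices, and they are determined by
\[R^1_{abcd}=1,\qquad R^1_{acdb}=-1,\qquad R^1_{adbc}=0\qquad(a<b<c<d).\]
Both tensors satisfy the first Bianchi identity.

Evaluate the entries $(a,a)$ and $(a,b)$ of $R\wedge Q-Q\wedge R=0$ on $(e_a,e_b,e_k)$, with $a,b,k$ distinct. For $s=0$ we get
\[(K_{ab}-K_{ak})Q_{abk}=0,\qquad(K_{ab}-K_{ak})Q_{kbb}=(K_{ab}-K_{bk})Q_{kaa}.\]
Fix $k$ and three other indices $a,b,c$. The equations of the second kind form a linear system for $Q_{kaa},Q_{kbb},Q_{kcc}$. Up to sign its determinant is
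\begin{align*}
&(K_{ab}-K_{ak})(K_{bc}-K_{bk})(K_{ca}-K_{ck})\\
&\qquad-(K_{ab}-K_{bk})(K_{bc}-K_{ck})(K_{ca}-K_{ak}),
\end{align*}
which is a nonzero polynomial in $K$. So for generic $K$ these equations force all components of $Q$ other than the $Q_{kkk}$ to vanish.

For $s\neq0$ the same equations still do not involve any $Q_{kkk}$, since $R^1$ vanishes when an index is repeated. The conclusion therefore persists for small $s$. The entry $(a,b)$, with $a\neq b$, now reads
\[R_{ab}\wedge(Q_{bbb}\vartheta^b-Q_{aaa}\vartheta^a)=0.\]
Evaluating it on $(e_c,e_d,e_b)$, with $a,b,c,d$ distinct, gives $sR^1_{abcd}Q_{bbb}=0$. For every $b$ some $R^1_{abcd}$ is nonzero. Hence $Q=0$. \qed

\textsc{Proof of part} (ii): suppose the curvature at $p$ is as in Lemma \ref{algebra}. The same then holds near $p$. Let $f\in C^{1,\alpha}$, with $2/3<\alpha<1$, solve \eqref{hermitian} there. Take a smooth orthonormal frame, with column of dual forms $\vartheta$ and Levi-Civita connection matrix $\Gamma$. Define matrices $U$ and $U_\ell$ by $df=U\vartheta$ and $df_\ell=U_\ell\vartheta$. Then $U^*U=\Id$. By Lemma \ref{commutator}, $H=U_\ell^*U_\ell$ satisfies
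\[H=\Id+O(\ell^{2\alpha}),\qquad dH=O(\ell^{2\alpha-1}).\]

Write $\Theta_\ell=U_\ell^{-1}dU_\ell=\Gamma_\ell+iQ_\ell$ with $\Gamma_\ell$ and $Q_\ell$ real. This form is $O(\ell^{\alpha-1})$. From $dH=\Theta_\ell^*H+H\Theta_\ell$ we see that
\[\Gamma_\ell+\Gamma_\ell^T=O(\ell^{2\alpha-1}),\qquad Q_\ell-Q_\ell^T=O(\ell^{2\alpha-1}).\]
From $d(U_\ell\vartheta)=0$ we get $d\vartheta=-\Gamma_\ell\wedge\vartheta$ and $Q_\ell\wedge\vartheta=0$. A matrix of $1$-forms is determined linearly by its symmetric part and its wedge product with $\vartheta$. Hence $\Gamma_\ell=\Gamma+O(\ell^{2\alpha-1})$. The imaginary part of $d\Theta_\ell+\Theta_\ell\wedge\Theta_\ell=0$ now gives
\begin{equation}\label{codazzi}
dQ_\ell+\Gamma\wedge Q_\ell+Q_\ell\wedge\Gamma=O(\ell^{3\alpha-2}).
\end{equation}

Fix $\alpha'\in(1/2,\alpha)$. We have $U_\ell\to U$ in $C^{\alpha'}$. By Lemma \ref{product}, $\Theta_\ell$ converges in $C^{\alpha'-1}$ to a limit $\Gamma+iQ$, and $dU=U(\Gamma+iQ)$. The distribution $Q$ is a totally symmetric tensor, because $Q=Q^T$ and $Q\wedge\vartheta=0$.

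Since $\alpha>2/3$, equation \eqref{codazzi} passes to the limit as $dQ+\Gamma\wedge Q+Q\wedge\Gamma=0$. This is a linear equation with smooth coefficients, so we may differentiate it. The result is $R\wedge Q-Q\wedge R=0$. The injective bundle map of Lemma \ref{algebra} has a smooth left inverse, and so $Q=0$.

Thus $dU=U\Gamma$. It follows that $U$ is smooth and that $0=d(dU)=UR$. Then $R=0$, which contradicts the injectivity. \qed

\section{Appendix: H\"older spaces and mollification}\label{appendix}

We write $\|\cdot\|_m$ for the $C^m$ norm and $[\cdot]_s$ for the H\"older seminorm of exponent $s\in(0,1)$. Fix a smooth kernel supported in the unit ball, with integral one and with vanishing moments of orders $1,\ldots,N-1$. It need not be positive. The operator $S_q$ is convolution with this kernel rescaled to the ball of radius $1/\mu_q$. The following estimates come from differentiating the kernel and from Taylor's formula.

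\begin{lemma}\label{mollifiers}
With the right sides taken over the ball of radius $1/\mu_q$ around the point in question,
\begin{itemize}
\item[(i)] $|\nabla^mS_qF|\leq C_m\mu_q^m\sup|F|$ for $m\geq0$;
\item[(ii)] $|F-S_qF|+\mu_q^{-m}|\nabla^mS_qF|\leq C_m\operatorname{osc}F$ for $m\geq1$;
\item[(iii)] $|\nabla^m(F-S_qF)|\leq C_m\mu_q^{-N}\sup|\nabla^{m+N}F|$ for $m\geq0$.
\end{itemize}
\end{lemma}

\begin{lemma}\label{series}
Let $K>1$ and $0<s<1$. If $|F_q|\leq CK^{-sq}$ and $|\nabla F_q|\leq CK^{(1-s)q}$ on a convex set, then $\sum_{q\geq0}F_q$ is of class $C^s$.
\end{lemma}

To see this for two points at distance $d$, use the gradient bound when $K^q\leq1/d$ and the uniform bound otherwise. The last two results are needed only in Section \ref{rigidity}.

\begin{lemma}[cf. \cite{CDS}]\label{commutator}
For a standard even mollifier, $0<s<1$ and $0<\ell\leq1$,
\[\|(uv)_\ell-u_\ell v_\ell\|_m\leq C_m\ell^{2s-m}[u]_s[v]_s.\]
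\end{lemma}

\begin{lemma}[cf. {\cite[Chapter 2]{BCD}}]\label{product}
For $1/2<s<1$, multiplication extends locally to a continuous bilinear map $C^s\times C^{s-1}\to C^{s-1}$, where $C^{s-1}=B^{s-1}_{\infty,\infty}$.
\end{lemma}

\end{document}
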